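\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Tb}{{\mathbb T}}
\newcommand{\Bb}{{\mathbb B}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\rh}{{\rm h}}
\newcommand{\rH}{{\rm H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\udim}{\overline{\dim}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Pesin's Formula in Infinite Volume]{Lattice Dynamical Systems, Pesin's Entropy Formula and Fuglede-Kadison Determinants}
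\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable amenable group, $M$ a compact manifold, and $T$ a $C^{1+\alpha}$ map of $M^\Gamma$ commuting with the shift. We prove Pesin's formula in infinite volume. For every invariant measure of finite relative entropy per site, the space-time entropy equals the sum per site of the positive Lyapunov exponents, and both equal the logarithm of the Fuglede-Kadison determinant of the linearized equation of motion. Neither hyperbolicity nor weak coupling is assumed, so the result covers coupled standard maps and classical spin lattices at every temperature. The proof combines an $\ell^2$-estimate for entropy, an approximation of the determinant by compressions, and a Newton iteration on partitions.
\end{abstract}


\maketitle

\section{Introduction}

Pesin's formula \cite{Pesin} identifies the entropy of a smooth volume-preserving diffeomorphism with the integral of the sum of its positive Lyapunov exponents. For an arbitrary invariant measure, the entropy is at most this integral \cite{Ruelle78}. In a system of infinitely many interacting sites both quantities are usually infinite, and the natural question is whether they agree \emph{per site}.

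The quantities involved go back to the 1980s. Ruelle \cite{Ruelle82} proposed that the exponents of an extended system have a distribution per unit volume, and such distributions were observed numerically \cite{LPR}. Sinai and Chernov \cite{SC} studied the entropy of the joint action of space and time translations, and Sinai \cite{Sinai} considered the Lyapunov spectrum obtained by letting the volume tend to infinity before the time. A multiplicative ergodic theorem suited to this setting was proved by Bowen, Hayes and Lin \cite{BHL}. The equality of the entropy per site with the sum per site of the positive exponents is in routine use in the physics of extensive chaos \cite{Grassberger, PP}. To our knowledge, it has been established for lattice systems only in two situations.

The first is perturbative. For weakly coupled uniformly hyperbolic maps, whose theory began with \cite{BS}, an entropy formula was obtained by Jiang \cite{Jiang}.

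The second is linear. If $T$ acts on $(\Rb/\Zb)^\Gamma$ by convolution with an element of $\Zb\Gamma$, its orbits form a principal algebraic action of $\Gamma\times\Zb$. The entropy of such an action is the logarithm of a Mahler measure when $\Gamma=\Zb^r$ \cite{LSW}, and of a Fuglede-Kadison determinant when $\Gamma$ is amenable, by the work of Deninger \cite{Den}, Li \cite{Li}, and Li and Thom \cite{LT}. Deninger \cite{Den11} related such determinants to Lyapunov exponents.

The extensions of Pesin theory to Banach spaces, such as \cite{BY}, require finitely many unstable directions and so do not apply here.

In this paper we prove the formula for nonlinear systems with arbitrary coupling. Let $\Gamma$ be a countable amenable group and let $M$ be a compact manifold of dimension $d$. We consider $C^{1+\alpha}$ \emph{lattice maps} $T$ of $X=M^\Gamma$ (Definition~\ref{D-map}). These include all shift-commuting maps given by a $C^{1+\alpha}$ local rule, and the time-one maps of smooth finite range Hamiltonians. A Borel probability measure $\mu$ on $X$ is called \emph{invariant} if it is preserved by both $\Gamma$ and $T$. Three objects are attached to it.
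\begin{itemize}
\item The \emph{space-time entropy} $\rh_\mu(T)$ is the entropy of the action of $\Gamma\times\Zb$ on the space of orbits $(x^t)_{t\in\Zb}$.
\item The \emph{Lyapunov distribution} $\nu_\mu$ is the limit of the spectral distributions per site of $\frac1n\log|DT^n|$. It is a measure of mass $d$ on $[-\infty,\infty)$; see Corollary~\ref{C-Lyapunov}.
\item The linearized equation of motion is the operator
\[
(Av)^t=v^t-DT(x^{t-1})v^{t-1}
\]
on square-summable space-time fields. It has a Fuglede-Kadison determinant $\det A$.
\end{itemize}
We say that $\mu$ has \emph{finite relative entropy per site} if, for finite $F\subseteq\Gamma$, the relative entropy of its marginal on $M^F$ with respect to normalized volume is $O(|F|)$. We prove

\begin{theorem}\label{T-main}
Let $\Gamma$ be a countable amenable group, $T$ a $C^{1+\alpha}$ lattice map of $M^\Gamma$, and $\mu$ an invariant measure of finite relative entropy per site. Then
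\[
\rh_\mu(T)=\int\max(\lambda,0)\,d\nu_\mu(\lambda)=\log\det A.
\]
\end{theorem}

This will follow from an estimate valid for all invariant measures. In it, $\udim\,\mu\in[0,d]$ denotes the upper information dimension per site, defined in \eqref{E-dim}.

\begin{theorem}\label{T-general}
For every $C^{1+\alpha}$ lattice map $T$ there is a constant $C$ such that every invariant measure $\mu$ satisfies
\[
0\le \log\det A-\rh_\mu(T)\le C\,(d-\udim\,\mu).
\]
\end{theorem}

Theorem~\ref{T-main} applies to every shift-invariant Gibbs state of a classical spin lattice, including those at a phase transition (Corollary~\ref{C-spin}). For coupled twist maps it gives a Thouless-type formula for the entropy (Corollary~\ref{C-twist}). When $\Gamma$ is trivial it is Pesin's formula, which for noninvertible maps is due to Liu \cite{Liu}.

The classical proofs \cite{Pesin, Mane, LY} use the splitting of the tangent space at a gap between exponents. In infinite volume the exponents may fill an interval, and nonuniformity is present somewhere in space at every instant. We use neither splittings nor invariant manifolds. Instead we follow the method by which Li \cite{Li} computed the entropy of algebraic actions: measure configurations in the normalized $\ell^2$-norm, disregard boundary terms of small rank, and compare the resulting count with determinants of compressions. The argument has three steps.

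First, in Section~\ref{S-ellipsoid}, we bound the conditional entropy of a field that is known to lie in an ellipsoid. This plays the role of \cite[Sections 4 and 5]{Li}. It yields Ruelle's inequality in Section~\ref{S-Ruelle}.

Second, in Section~\ref{S-det}, we express $\det A$ through the compressions of $AA^*$ to time intervals, in the manner of the Szeg\H{o}-type theorems of \cite{Den, LT}. This identifies $\log\det A$ with the sum of the positive exponents. It also controls the small eigenvalues of the compressions, uniformly in the length of the interval.

Third, in Section~\ref{S-Newton}, we deal with the nonlinearity. An orbit of length $N$ can be linearized at a scale exponentially small in $N$, whereas entropy is computed at a fixed scale. We join the two scales by $O(\log N)$ refinements of the form $\eps\mapsto\eps^{1+\beta}$, as in Newton's method. Apart from the initial condition, a refinement reveals significant new information only in directions where $A$ is nearly singular. The total is small because $\log|A|$ is integrable.

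Both theorems, and their consequences, are proved in Section~\ref{S-proof}. Background is collected in Section~\ref{S-prelim}, and Hamiltonian flows are treated in an appendix.

We point out two limits of the results. The single-site space is compact, so anharmonic chains with unbounded variables are not covered. Also, the exponents are those of the infinite system. We make no claim that they are limits of the exponents of periodic boxes, and Example~\ref{E-order} shows that this can fail.

Throughout, $e$ is the identity of $\Gamma$, $\log^+=\max(\log,0)$, and $\Bb$ is the closed unit ball of the Euclidean space at hand. Limits over $F$ are taken along a fixed left F{\o}lner sequence, with $F=\Gamma$ when $\Gamma$ is finite.

\section{Preliminaries}\label{S-prelim}

Fix a smooth embedding of the compact boundaryless manifold $M$ in $\Rb^m$. The group $\Gamma$ acts on $X=M^\Gamma$ by $(\gamma x)_g=x_{g\gamma}$. In this section $T:X\to X$ is continuous and commutes with $\Gamma$, and $\mu$ is invariant.

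\subsection{Background on Entropy}

For a finite Borel partition $\xi$, put $\xi^F=\bigvee_{\gamma\in F}\gamma^{-1}\xi$, and let $\xi^\Gamma$ be the $\sigma$-algebra generated by all translates of $\xi$. The entropy per site and its conditional version are
\[
\rh(\xi)=\lim_F\frac{\rH(\xi^F)}{|F|},\qquad
\rh(\xi|\zeta)=\lim_F\frac{\rH(\xi^F|\zeta^\Gamma)}{|F|}.
\]
The quantity $\rh(\xi|\zeta)$ is subadditive in $\xi$, decreases when $\zeta$ is refined, is at most $\rH(\xi|\zeta^\Gamma)$, and is unchanged when $T^{-1}$ is applied to both partitions. We use the addition formula \cite[Theorem 4.4]{WZ}, \cite[Theorem 0.2]{Dan} in the form
\begin{equation}\label{E-addition}
\rh(\xi\vee\zeta)=\rh(\zeta)+\rh(\xi|\zeta).
\end{equation}
Writing $\xi^{[0,N]}=\bigvee_{t=0}^NT^{-t}\xi$, set
\[
\rh_\mu(T,\xi)=\lim_{N\to\infty}\frac1N\rh(\xi^{[0,N]}),\qquad
\rh_\mu(T)=\sup_\xi\rh_\mu(T,\xi).
\]
As usual $\rh_\mu(T^n)=n\,\rh_\mu(T)$. From \eqref{E-addition} we get
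\begin{equation}\label{E-basic}
\rh_\mu(T,\xi)\le\rh(T^{-1}\xi|\xi),\qquad
\rh_\mu(T,\zeta)\le\rh_\mu(T,\xi)+\rH(\zeta|\xi^\Gamma).
\end{equation}

\begin{notation}
For $\eps>0$ and $\theta\in[0,1]$, define $q_{\eps,\theta}:\Rb^n\to\Zb^n$ by $q_{\eps,\theta}(z)_i=\lfloor z_i/\eps+\theta\rfloor$. Let $\xi_{\eps,\theta}$ be the partition of $X$ according to the value of $q_{\eps,\theta}(x_e)$, and put
\[
S_N(\eps)=\int_0^1\rh\big(\xi_{\eps,\theta}^{[0,N]}\big)\,d\theta .
\]
\end{notation}

A cube of one grid meets at most $2^m$ cubes of another grid of the same mesh, so
\begin{equation}\label{E-offset}
\rH(\xi_{\eps,\theta}|\xi_{\eps,\theta'})\le m\log2 .
\end{equation}
The $\sigma$-algebras $\xi_{2^{-j},0}^\Gamma$ increase to the Borel $\sigma$-algebra. By \eqref{E-basic}, and by bounded convergence, respectively,
\begin{equation}\label{E-scales}
\rh_\mu(T)=\lim_{j\to\infty}\rh_\mu(T,\xi_{2^{-j},0}),\qquad
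\lim_{N\to\infty}\frac{S_N(\eps)}N\le\rh_\mu(T).
\end{equation}
The \emph{upper information dimension per site} (compare \cite{GS}) is
\begin{equation}\label{E-dim}
\udim\,\mu=\limsup_{\eps\to0}\frac{S_0(\eps)}{\log(1/\eps)} .
\end{equation}
It is at most $d$, since $M$ meets $O(\eps^{-d})$ cubes of mesh $\eps$.

\begin{lemma}\label{L-full}
If $\mu$ has finite relative entropy per site, then $\udim\,\mu=d$.
\end{lemma}

\begin{proof}
An atom of $\xi_{\eps,\theta}^F$ has normalized volume at most $(C_1\eps^d)^{|F|}$, with $C_1$ depending only on $M$. Relative entropy does not increase on passing to a partition. So if it is at most $C_2|F|$ on $M^F$, then $\rH(\xi_{\eps,\theta}^F)\ge|F|(d\log(1/\eps)-\log C_1-C_2)$.
\end{proof}

\subsection{Background on Operators and Determinants}

Let $\cM_k$ be the algebra of essentially bounded measurable families $B=(B(x))_{x\in X}$ of operators on $\ell^2(\Gamma,\Cb^k)$ whose $k\times k$ blocks satisfy $B(x)_{g\gamma,g'\gamma}=B(\gamma x)_{g,g'}$. It is a finite von Neumann algebra, with the faithful normal trace
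\[
\tau(B)=\int\tr B(x)_{e,e}\,d\mu(x),\qquad\tau(1)=k .
\]
The map $B\mapsto B\circ T$ preserves $\tau$. The determinant of $B$ is $\det B=\exp\tau(\log|B|)$, understood as $0$ if the spectral distribution of $|B|$ has an atom at $0$ or its logarithmic integral diverges. It is multiplicative, invariant under adjoints, and monotone on positive operators \cite{FK}. A unipotent block triangular operator has determinant $1$.

Call $B$ \emph{summable} if it is Borel, satisfies the above identity everywhere, and
\[
\|B\|_1:=\sum_{g\in\Gamma}\sup_x\|B(x)_{e,g}\|<\infty .
\]
Summable families form a $*$-algebra on which $\|\cdot\|_1$ is submultiplicative. Each $B(x)$ then acts on both $\ell^2$ and $\ell^\infty$ with norm at most $\|B\|_1$. Here $\|v\|_\infty=\sup_g|v_g|$, and $|\cdot|$ is the Euclidean norm. We write $B_F$ for the compression of $B$ to $\ell^2(F,\Cb^k)$. The next lemma is standard; compare \cite[Section 7]{Li}.

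\begin{lemma}\label{L-compress}
Let $B$ be summable.
\begin{enumerate}
\item Uniformly in $x$ and in $\|v\|_\infty\le1$, one has
\[
\|B(x)(1_Fv)-1_FB(x)v\|_2=o(|F|^{1/2}).
\]
\item If $B$ is self-adjoint and $f$ is continuous, then
\[
\lim_F\frac1{|F|}\int\tr f(B(x)_F)\,d\mu(x)=\tau(f(B)).
\]
If $f$ is only upper semicontinuous and locally bounded, the upper limit is at most $\tau(f(B))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm in (1) is at most $\sum_g\sup_x\|B(x)_{e,g}\|\,|F\triangle g^{-1}F|^{1/2}$, and dominated convergence applies.

For (2), uniform approximation reduces the continuous case to $f(s)=s^j$ and to $B$ with $B_{e,g}=0$ outside a finite symmetric set $K\ni e$. The diagonal blocks of $(B_F)^j$ and $B^j$ at $g$ then agree whenever $K^jg\subseteq F$, which holds for all but $o(|F|)$ elements of $F$. An upper semicontinuous function is a decreasing limit of continuous ones.
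\end{proof}

We also recall Jensen's inequality for traces \cite{BK}.

\begin{lemma}\label{L-Jensen}
Let $H$ be a self-adjoint element of a von Neumann algebra with a faithful normal semifinite trace $\tau$, and let $p$ be a projection of finite trace. If $f$ is continuous and convex on an interval containing the spectrum of $H$, then $\tau(f(pHp))\le\tau(pf(H)p)$, the left side being computed in the corner defined by $p$.
\end{lemma}

\begin{proof}
For a nonzero spectral projection $p'\le p$ of $pHp$, the scalar Jensen inequality gives $\tau(p')f(\tau(p'H)/\tau(p'))\le\tau(p'f(H))$. Sum over a partition of the spectrum into intervals, and let their lengths tend to $0$.
\end{proof}

\subsection{Lattice Maps}

Let $P(x)$ be the diagonal operator whose block at $g$ is the orthogonal projection of $\Rb^m$ onto the tangent space of $M$ at $x_g$. Thus $P\in\cM_m$ and $\tau(P)=d$.

\begin{definition}\label{D-map}
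Let $0<\alpha\le1$. A continuous map $T:X\to X$ commuting with $\Gamma$ is a \emph{$C^{1+\alpha}$ lattice map} if there are a real summable $D\in\cM_m$ with $D=DP$, and a constant $L$, such that for all $x,y\in X$,
\begin{equation}\label{E-Taylor}
\|Ty-Tx-D(x)(y-x)\|_\infty\le L\|y-x\|_\infty^{1+\alpha}.
\end{equation}
\end{definition}

On tangent vectors, $D$ is the derivative $DT$. If $(Tx)_e=\varphi(x|_K)$ for a finite set $K$ and a $C^{1+\alpha}$ map $\varphi:M^K\to M$, we say that $T$ has \emph{finite range}. Such a map satisfies the definition: compose $\varphi$ with the nearest point retraction onto $M^K$ and use Taylor's formula.

From now on $T$ is a $C^{1+\alpha}$ lattice map. Enlarging $L$, we assume that $L\ge2$, that $\|D\|_1\le L$, that $T$ is $L$-Lipschitz for $\|\cdot\|_\infty$, and that
\begin{equation}\label{E-normal}
\|(1-P(x))(y-x)\|_\infty\le L\|y-x\|_\infty^{1+\alpha}\qquad(x,y\in X).
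\end{equation}
Put $J_0=1$ and $J_n(x)=D(T^{n-1}x)\cdots D(x)$. If $\|T^ty-T^tx\|_\infty\le s$ for $0\le t<n$, then \eqref{E-Taylor} and induction give
\begin{equation}\label{E-iterate}
\|T^ny-T^nx-J_n(x)(y-x)\|_\infty\le L^{n+1}s^{1+\alpha}.
\end{equation}

The space $\hat X=\{(x^t)_{t\in\Zb}:x^{t+1}=Tx^t\}$ has a unique probability measure under which every $x^t$ has law $\mu$. This measure is invariant under $\Gamma\times\Zb$. Let $\hat\tau$ be the trace defined as above for this action. The operator $A$ of the introduction acts on $\ell^2(\Gamma\times\Zb,\Cb^m)$ by
\[
(Av)^t=v^t-D(x^{t-1})v^{t-1},
\]
and $\det A=\exp\hat\tau(\log|A|)$. On normal vectors $A$ is the identity.

\section{An $\ell^2$-Estimate for Entropy}\label{S-ellipsoid}

The goal of this section is Lemma~\ref{L-field}, the source of all our entropy estimates. Its important feature is that the error term can be made small, rather than merely bounded, per coordinate. This is the reason for averaging over the offset $\theta$.

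Define the upper semicontinuous function
\[
\psi(s)=\log(3s)\quad(s\ge1),\qquad\psi(s)=0\quad(0\le s<1).
\]

\begin{lemma}\label{L-ellipsoid}
Let $R$ be a positive definite $n\times n$ matrix, and let $z$ be a random vector with values in $c+\sqrt n\,R\Bb$ for some $c\in\Rb^n$. For $\delta>0$ and $0<\kappa\le1$,
\[
\int_0^1\rH(q_{\delta,\theta}(z))\,d\theta\le\tr\psi\Big(\frac R{\kappa\delta}\Big)+5n\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
Put $s=\kappa\delta$. Let $V$ be the span of the eigenvectors of $R$ with eigenvalues $r_i\ge s$, and let $E$ be the projection of $\sqrt nR\Bb$ to $V$. Choose a maximal $s\sqrt n$-separated subset of $E$. The open balls in $V$ of radius $s\sqrt n/2$ about its points are disjoint and lie in $\frac32E$. Hence it has at most $\prod_{r_i\ge s}3r_i/s=\exp\tr\psi(R/s)$ points.

The component of $z-c$ orthogonal to $V$ has norm at most $s\sqrt n$. So there is a Borel function $\hat z$ of $z$ with
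\[
\rH(\hat z)\le\tr\psi(R/s),\qquad|z-\hat z|\le2s\sqrt n .
\]
Put $w_\theta=q_{\delta,\theta}(z)-q_{\delta,\theta}(\hat z)$. Since $\int_0^1|\lfloor a+\theta\rfloor-\lfloor b+\theta\rfloor|\,d\theta=|a-b|$, we have
\[
\int_0^1\sum_{i=1}^n\Eb|w_{\theta,i}|\,d\theta=\frac1\delta\,\Eb\sum_{i=1}^n|z_i-\hat z_i|\le2\kappa n .
\]
An integer random variable $w$ with $\Eb|w|=t$ has entropy at most $3\sqrt t$. Indeed, the geometric law maximizes entropy for a given mean, so $\rH(|w|)\le\log(1+t)+t\log(1+1/t)\le2\sqrt t$. The sign adds at most $\min(1,t)\le\sqrt t$.

Now $\rH(q_{\delta,\theta}(z))\le\rH(\hat z)+\sum_i\rH(w_{\theta,i})$. By concavity of the square root, the average of the last sum over $\theta$ is at most $3n\sqrt{2\kappa}\le5n\sqrt\kappa$.
\end{proof}

Two points have the \emph{same $\zeta$-name} if they lie in the same atom of $\gamma^{-1}\zeta$ for every $\gamma\in\Gamma$. We identify a finite-valued function with the partition into its level sets.

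\begin{lemma}\label{L-field}
Let $\zeta$ be a finite Borel partition and $z:X\to\Rb^k$ a bounded Borel map. Let $Q\in\cM_k$ be real and summable with every $Q(x)\ge0$, and let $r:[0,\infty)\to(0,\infty)$ be continuous. Suppose that for all sufficiently invariant $F$, and all $x,y$ with the same $\zeta$-name,
\begin{equation}\label{E-contain}
\big(z(gy)-z(gx)\big)_{g\in F}\in\sqrt{k|F|}\;r(Q(x)_F)\,\Bb .
\end{equation}
Then for $\delta>0$ and $0<\kappa\le1$,
\[
\int_0^1\rh(q_{\delta,\theta}\circ z\,|\,\zeta)\,d\theta\le\tau\Big(\psi\Big(\frac{r(Q)}{\kappa\delta}\Big)\Big)+5k\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
Let $\mu_x$ be the conditional measures of $\mu$ given $\zeta^\Gamma$. For almost every $x$, the measure $\mu_x$ is carried by the points with the same $\zeta$-name as $x$. Apply Lemma~\ref{L-ellipsoid} to the vector $(z(gy))_{g\in F}$, with $y$ distributed according to $\mu_x$ and $R=r(Q(x)_F)$. Integration in $x$ gives
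\[
\int_0^1\rH\big((q_{\delta,\theta}\circ z)^F\,|\,\zeta^\Gamma\big)\,d\theta
\le\int\tr\psi\Big(\frac{r(Q(x)_F)}{\kappa\delta}\Big)d\mu(x)+5k|F|\sqrt\kappa .
\]
Divide by $|F|$. Then use bounded convergence on the left and Lemma~\ref{L-compress}(2) on the right.
\end{proof}

\section{Approximation of the Determinant}\label{S-det}

This section is linear, and uses only that $D$ is summable with $\|D\|_1\le L$.

\begin{notation}
For $N\ge1$, let $A_N(x)$ send $(v^0,\dots,v^N)$ to
\[
\big(v^t-D(T^{t-1}x)v^{t-1}\big)_{1\le t\le N}.
\]
Put $H=AA^*$ and $H_N=A_NA_N^*\in\cM_{mN}$. Thus $H_N$ is the compression of $H$ to $\Gamma\times\{1,\dots,N\}$. Set
\[
a_N=\tfrac12\,\tau\big(\log(1+J_N^*J_N)\big),\qquad b_N=\tfrac12\,\tau(\log H_N).
\]
\end{notation}

\begin{lemma}\label{L-Gram}
The operator $H_N$ is invertible, and
\[
b_N=\tfrac12\,\tau\Big(\log\sum_{t=0}^NJ_t^*J_t\Big)\ge a_N\ge0 .
\]
\end{lemma}

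\begin{proof}
Let $W$ be the column with entries $J_1,\dots,J_N$. Let $U$ be the restriction of $A_N$ to the vectors with $v^0=0$; it is unipotent and triangular. Since $A_N(v^0,Wv^0)=0$, we have $A_N(v^0,v')=U(v'-Wv^0)$. Hence $H_N=U(1+WW^*)U^*$, and
\[
\det H_N=\det(1+WW^*)=\det(1+W^*W).
\]
The inequalities follow from monotonicity of the determinant.
\end{proof}

\begin{theorem}\label{T-det}
One has
\[
\log\det A=\lim_{n\to\infty}\frac{a_n}n=\inf_n\frac{a_n}n=\lim_{n\to\infty}\frac1n\tau(\log^+|J_n|)\ge0 .
\]
Moreover, $\omega(c):=\hat\tau(\log^+(c/H))$ tends to $0$ as $c\to0$, and
\begin{equation}\label{E-uniform}
\tau\big(\log^+(c/H_N)\big)\le N\omega(c)\qquad(c>0,\ N\ge1).
\end{equation}
\end{theorem}

\begin{proof}
The operator $H$ is tridiagonal in time. So the diagonal blocks of $(H_N)^j$ and $H^j$ agree at times $j<t\le N-j$. By polynomial approximation, $\frac1N\tau(f(H_N))\to\hat\tau(f(H))$ for every continuous $f$. In particular, for $\eta>0$,
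\[
\hat\tau(\log(H+\eta))=\lim_N\frac1N\tau(\log(H_N+\eta))\ge\limsup_N\frac{2b_N}N\ge0 .
\]
Letting $\eta\to0$, we see that $H$ is injective, that $\log H$ is integrable, and that $\log\det A\ge\limsup_Nb_N/N$. Integrability gives $\omega(c)\to0$.

Regard $H$ as an element of the semifinite algebra of $\Gamma$-equivariant families on $\ell^2(\Gamma\times\Zb,\Cb^m)$. Lemma~\ref{L-Jensen} gives $\tau(f(H_N))\le N\hat\tau(f(H))$ for continuous convex $f$. Taking $f(s)=\log^+(c/(s+\eta))$ and letting $\eta\to0$ proves \eqref{E-uniform}. Taking $f(s)=-\log(s+\eta)$ gives $b_N\ge N\log\det A$. Therefore
\begin{equation}\label{E-Szego}
\lim_{N\to\infty}b_N/N=\log\det A .
\end{equation}

Fix $n$. For $jn\le t<(j+1)n$ we have $J_t^*J_t\le L^{2n}J_{jn}^*J_{jn}$. Let $H_K'$ be the analogue of $H_K$ for the map $T^n$ and the operator $J_n$. Applying Lemma~\ref{L-Gram} to both systems, we obtain
\[
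2b_{Kn}\le m\log(nL^{2n})+\tau(\log H_K').
\]
The $K$ diagonal blocks of $H_K'$ are the operators $(1+J_nJ_n^*)\circ T^{jn}$, $0\le j<K$. Lemma~\ref{L-Jensen}, applied to each block with $f=-\log$, shows that $\tau(\log H_K')\le2Ka_n$. Letting $K\to\infty$ in \eqref{E-Szego}, we get
\[
\log\det A\le a_n/n\le b_n/n .
\]
Together with \eqref{E-Szego}, this proves the first two equalities. The third follows from $0\le\frac12\log(1+s^2)-\log^+s\le\frac12\log2$.
\end{proof}

Since $J_n=J_nP$, the operator $|J_n|$ commutes with $P$. Define a measure $\nu_n$ of mass $d$ on $[-\infty,\log L]$ by
\[
\nu_n(E)=\tau\big(P\,1_E(\tfrac1n\log|J_n|)\big).
\]
The existence of its limit belongs to the theory developed in \cite{Sinai, BHL}. Here it is a consequence of Theorem~\ref{T-det}.

\begin{corollary}\label{C-Lyapunov}
The measures $\nu_n$ converge weakly to a measure $\nu_\mu$, and $\int\max(\lambda,0)\,d\nu_\mu(\lambda)=\log\det A$.
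\end{corollary}

\begin{proof}
For $s\in\Rb$ we have $\int\max(\lambda-s,0)\,d\nu_n=\frac1n\tau(\log^+|e^{-sn}J_n|)$. This converges, by Theorem~\ref{T-det} applied to $e^{-s}D$. These functions of $\lambda$, together with the constants, span a dense subspace of $C([-\infty,\log L])$. The case $s=0$ gives the formula.
\end{proof}

\section{Proof of $\rh_\mu(T)\le\log\det A$}\label{S-Ruelle}

With Lemma~\ref{L-field} in place of a count of cubes, Ruelle's argument \cite{Ruelle78} carries over to infinite volume.

\begin{proposition}\label{P-Ruelle}
Every invariant measure satisfies $\rh_\mu(T)\le\log\det A$.
\end{proposition}

\begin{proof}
Fix $n$, and put $J=J_n$ and $\xi=\xi_{\eps,0}$. Let $x,y$ have the same $\xi$-name, and put $u=y-x$, so that $\|u\|_\infty\le\sqrt m\,\eps$. If $\eps$ is small enough in terms of $n$, the Lipschitz bound and \eqref{E-iterate} give
\[
\|T^ny-T^nx-J(x)u\|_\infty\le\sqrt m\,\eps .
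\]
By Lemma~\ref{L-compress}(1), for sufficiently invariant $F$ we can write
\[
(T^ny-T^nx)|_F=J(x)_F\,u|_F+w,\qquad|w|\le2\eps\sqrt{m|F|}.
\]
The pair $(u|_F,w)$ has norm at most $3\eps\sqrt{m|F|}$. The matrix $(J_F\ \ 1)$ maps the unit ball onto $(1+J_FJ_F^*)^{1/2}\Bb$, and $J_FJ_F^*\le(JJ^*)_F$. Thus \eqref{E-contain} holds with
\[
z(x)=(T^nx)_e,\qquad Q=JJ^*,\qquad r(s)=3\eps(1+s)^{1/2}.
\]
Lemma~\ref{L-field} with $\delta=\eps$ and $\kappa=1$ gives
\[
\int_0^1\rh(T^{-n}\xi_{\eps,\theta}|\xi)\,d\theta\le a_n+m\log9+5m .
\]
By \eqref{E-basic} for $T^n$ and \eqref{E-offset}, we get $\rh_\mu(T^n,\xi)\le a_n+8m$. Let $\eps=2^{-j}\to0$. Then \eqref{E-scales} for $T^n$ yields $n\,\rh_\mu(T)\le a_n+8m$, and Theorem~\ref{T-det} completes the proof.
\end{proof}

\section{Newton Iteration for Partitions}\label{S-Newton}

Here we show that observing an orbit more precisely reveals little beyond further digits of its initial point (Proposition~\ref{P-Newton}). The measure $\mu$ is still an arbitrary invariant measure.

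Put $\beta=\alpha/4$. Fix $0<\eps_*<1/3$ such that
\begin{equation}\label{E-small}
2Lm\,\eps^\beta\le1\quad\text{and}\quad6\log(1/\eps)\le\eps^{-\beta}\qquad(0<\eps\le\eps_*).
\end{equation}

\begin{lemma}\label{L-step}
Let $N\ge1$, $0<\eps\le\eps_*$ and $\ell=\log(1/\eps)$. Then
\begin{align*}
S_N(\eps^{1+\beta})\le S_N(\eps)&+d\big(\beta\ell+\log(6\ell)\big)\\
&+2\beta\ell\;\tau\big(1_{[0,\eps^{2\beta}]}(H_N)\big)+\frac{10mN}{\sqrt\ell}.
\end{align*}
\end{lemma}

\begin{proof}
Put $k=m(N+1)$ and $z(x)=((T^tx)_e)_{0\le t\le N}$. Define the summable operator $B\in\cM_k$ by
\[
Bv=\big((1-P)v^0,\;A_Nv\big),
\]
and put $Q=B^*B$. Since $D(1-P)=0$, we have $BB^*=(1-P)\oplus H_N$. The operators $B^*B$ and $BB^*$ have the same spectral distribution, so
\begin{equation}\label{E-count}
\tau(1_{[0,s]}(Q))=d+\tau(1_{[0,s]}(H_N))\qquad(0\le s<1).
\end{equation}

Fix $\theta'$ and put $\zeta=\xi_{\eps,\theta'}^{[0,N]}$. Let $x,y$ have the same $\zeta$-name, and put $u^t=T^ty-T^tx$ for $0\le t\le N$. Then $\|u^t\|_\infty\le\sqrt m\,\eps$. By \eqref{E-Taylor}, \eqref{E-normal} and \eqref{E-small}, at each site $g$,
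\[
|u_g|^2\le k\eps^2,\qquad
|(B(x)u)_g|^2\le(N+1)L^2m^2\eps^{2+8\beta}\le\tfrac14k\,\eps^{2+6\beta}.
\]
For sufficiently invariant $F$, Lemma~\ref{L-compress}(1) gives $\|B(x)(1_Fu)\|_2^2\le k|F|\eps^{2+6\beta}$. Therefore
\[
\big\langle(1+\eps^{-6\beta}Q(x)_F)\,u|_F,\;u|_F\big\rangle\le2k|F|\eps^2 .
\]
So \eqref{E-contain} holds with $r(s)=2\eps(1+\eps^{-6\beta}s)^{-1/2}$.

Take $\delta=\eps^{1+\beta}$ and $\kappa=1/\ell$. Then
\[
\frac{r(s)}{\kappa\delta}=2\ell\eps^{-\beta}(1+\eps^{-6\beta}s)^{-1/2}.
\]
By \eqref{E-small}, this is less than $1$ when $s>\eps^{2\beta}$. For all $s$, its image under $\psi$ is at most $\beta\ell+\log(6\ell)$, which is at most $2\beta\ell$. Lemma~\ref{L-field} and \eqref{E-count} now bound $\int_0^1\rh(\xi_{\delta,\theta}^{[0,N]}|\zeta)\,d\theta$ by the sum of the last three terms in the statement. Apply \eqref{E-addition} and integrate over $\theta'$.
\end{proof}

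\begin{proposition}\label{P-Newton}
There is a function $\eta$ on $(0,\eps_*]$, with $\eta(\eps)\to0$ as $\eps\to0$, having the following property. Put $\eps_j=\eps^{(1+\beta)^j}$ and $\ell_j=\log(1/\eps_j)$. Then for all $N\ge1$ and $i\ge0$,
\[
S_N(\eps_i)\le S_N(\eps)+d\,\ell_i+d\,i\log(6\ell_i)+N\eta(\eps).
\]
\end{proposition}

\begin{proof}
Add the inequalities of Lemma~\ref{L-step} for $\eps_0,\dots,\eps_{i-1}$. Since $\beta\ell_j=\ell_{j+1}-\ell_j$, the terms with the factor $d$ sum to at most $d\ell_i+di\log(6\ell_i)$.

To handle the spectral terms, put
\[
f(s)=\sum_{j\ge0}2\beta\ell_j\,1_{[0,\eps_j^{2\beta}]}(s)\qquad(s>0).
\]
This vanishes for $s>\eps^{2\beta}$. For $s\le\eps^{2\beta}$ it is a finite geometric sum with ratio $1+\beta$, whose largest term is at most $\log(1/s)$. In that range $\log(1/s)\le2\log(\eps^\beta/s)$. Hence, for all $s>0$,
\[
f(s)\le\frac{2(1+\beta)}\beta\log^+\frac{\eps^\beta}s\le\frac3\beta\log^+\frac{\eps^\beta}s .
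\]
By \eqref{E-uniform}, the spectral terms sum to at most $3N\omega(\eps^\beta)/\beta$. We may therefore take
\[
\eta(\eps)=\frac3\beta\,\omega(\eps^\beta)+\frac{10m}{\sqrt{\log(1/\eps)}}\sum_{j\ge0}(1+\beta)^{-j/2},
\]
which tends to $0$ by Theorem~\ref{T-det}.
\end{proof}

\section{Proofs of the Main Theorems and Consequences}\label{S-proof}

It remains to estimate $S_N$ from below, at a scale where $T^N$ is nearly linear.

\begin{lemma}\label{L-fine}
Let $0<\delta\le\eps_*$ and $\delta^{1+3\beta}\le\sigma\le\delta^{1+\beta}$. Let $N\ge1$ satisfy $L^N\le\delta^{-\beta}$. Then
\[
a_N\le S_N(\delta)-S_0(\sigma)+d\log(\delta/\sigma)+8m .
\]
\end{lemma}

\begin{proof}
Put $J=J_N$ and $\rho=\delta/\sigma$, so that $\rho\ge L^N$. Fix $\theta'$ and put $\zeta=\xi_{\delta,\theta'}^{[0,N]}$. Let $x,y$ have the same $\zeta$-name, and put $u=y-x$. By \eqref{E-iterate}, \eqref{E-normal} and \eqref{E-small},
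\begin{align*}
\|u\|_\infty&\le\sqrt m\,\delta,\\
\|J(x)u\|_\infty&\le\sqrt m\,\delta+L^{N+1}m\,\delta^{1+4\beta}\le2\sqrt m\,\delta,\\
\|(1-P(x))u\|_\infty&\le Lm\,\delta^{1+4\beta}\le\sigma .
\end{align*}
Put $Q=J^*J+\rho^2(1-P)$. For sufficiently invariant $F$, Lemma~\ref{L-compress}(1) gives
\[
\big\langle(1+Q(x)_F)\,u|_F,\;u|_F\big\rangle\le(1+5+1)\,m|F|\delta^2 .
\]
So \eqref{E-contain} holds with $z(x)=x_e$ and $r(s)=3\delta(1+s)^{-1/2}$.

Since $J=JP$ and $\|J\|\le\rho$, we have $Q\le\rho^2$, and hence $r(Q)/\sigma\ge1$. It follows that
\begin{align*}
\tau\big(\psi(r(Q)/\sigma)\big)&=m\log(9\rho)-\tfrac12\tau(\log(1+Q))\\
&=m\log(9\rho)-a_N-\tfrac{m-d}2\log(1+\rho^2)\\
&\le m\log9+d\log\rho-a_N .
\end{align*}
Apply Lemma~\ref{L-field} with mesh $\sigma$ and $\kappa=1$. By \eqref{E-addition}, we get $S_0(\sigma)\le\rh(\zeta)+d\log\rho-a_N+8m$. Integrate over $\theta'$.
\end{proof}

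\begin{proof}[Proof of Theorem~\ref{T-general}]
The first inequality is Proposition~\ref{P-Ruelle}. For the second, fix $\eps\le\eps_*$ and use the notation of Proposition~\ref{P-Newton}. Let $\sigma\to0$ along a sequence realizing the upper limit in \eqref{E-dim}. For each small $\sigma$, define $i$, $\delta$ and $N$ by
\[
\eps_{i+2}<\sigma\le\eps_{i+1},\qquad\delta=\eps_i,\qquad N=\Big\lfloor\frac{\beta\ell_i}{\log L}\Big\rfloor .
\]
Since $(1+\beta)^2\le1+3\beta$, Lemma~\ref{L-fine} applies. Combining it with Proposition~\ref{P-Newton} gives
\begin{equation}\label{E-final}
a_N\le S_N(\eps)+N\eta(\eps)+\Big(d\log\frac1\sigma-S_0(\sigma)\Big)+di\log(6\ell_i)+8m .
\end{equation}
As $\sigma\to0$ we have $N\to\infty$, $\ell_i=O(N)$ and $i=O(\log N)$. So the last two terms are $o(N)$. The bracket equals $(d-\udim\,\mu+o(1))\log(1/\sigma)$, and
\[
\log\frac1\sigma\le(1+\beta)^2\ell_i\le\frac{7\log L}\alpha\,(N+1).
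\]
Divide \eqref{E-final} by $N$ and pass to the limit. Theorem~\ref{T-det} and \eqref{E-scales} yield
\[
\log\det A\le\rh_\mu(T)+\eta(\eps)+\frac{7\log L}\alpha\,(d-\udim\,\mu).
\]
Letting $\eps\to0$ proves the theorem, with $C=7\alpha^{-1}\log L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
By Lemma~\ref{L-full} and Theorem~\ref{T-general}, we have $\rh_\mu(T)=\log\det A$. The other equality is Corollary~\ref{C-Lyapunov}.
\end{proof}

Our first application includes the classical Heisenberg model, for which $M=S^2$. The terminology is recalled in Appendix~\ref{A-flow}, and the result follows from Theorem~\ref{T-main} and Proposition~\ref{P-flow}.

\begin{corollary}\label{C-spin}
Let $M$ be a compact symplectic manifold, and let $T$ be the time-one map of a smooth, shift-invariant, finite range Hamiltonian on $M^\Gamma$. For every shift-invariant Gibbs state $\mu$, at any temperature,
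\[
\rh_\mu(T)=\int\max(\lambda,0)\,d\nu_\mu(\lambda).
\]
In particular, the space-time entropy is positive if and only if $\nu_\mu((0,\infty))>0$.
\end{corollary}

Next let $\Tb=\Rb/\Zb$. Let $f:\Tb^\Gamma\to\Tb^\Gamma$ be a smooth finite range map commuting with $\Gamma$, with derivative $W(q)$. The map
\begin{equation}\label{E-twist}
T(q,p)=\big(q+p+f(q),\;p+f(q)\big)
\end{equation}
of $(\Tb^2)^\Gamma$ is a composition of two shears, so it preserves the Haar measure $\mu$. Lattices of coupled standard maps have this form. On $\ell^2(\Gamma\times\Zb)$, put $(Sv)^t=v^{t-1}$ and $(Wv)^t=W(q^t)v^t$.

\begin{corollary}\label{C-twist}
For the map \eqref{E-twist},
\[
\rh_\mu(T)=\log\det(2-S-S^{-1}+W).
\]
If $W(q)\ge0$ for all $q$ and $W$ is not identically zero, then $\rh_\mu(T)>0$.
\end{corollary}

\begin{proof}
Embed $\Tb^2$ isometrically and use its standard frame. On tangent vectors,
\[
A=1-S\begin{pmatrix}1+W&1\\W&1\end{pmatrix}
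=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1-S&-1\\-SW&1-S\end{pmatrix}.
\]
Row and column operations using the entry $-1$ show that $\det A=\det((1-S)^2-SW)$. This gives the formula, since $S$ is unitary.

Put $K=2-S-S^{-1}$. Then $\log\det K=\int_0^1\log|1-e^{2\pi it}|^2\,dt=0$. If $W\ge0$, it follows that
\[
\log\det(K+W)=\int_0^\infty\hat\tau\big((K+s)^{-1}-(K+W+s)^{-1}\big)\,ds .
\]
The operator under the trace is positive, and it is nonzero when $W\ne0$. As $\hat\tau$ is faithful, the integral is positive.
\end{proof}

For instance, take $\Gamma=\Zb^r$ and $f(q)_g=\sum_{|g'-g|=1}\varphi(q_g-q_{g'})$, where $\varphi:\Tb\to\Tb$ is smooth, odd and nonconstant, with $\varphi'\ge0$. Then $W(q)$ is a Laplacian with nonnegative conductances. So the entropy is positive, even if $\varphi'$ vanishes on an interval.

Finally we compare with finite systems. A finite range map of $M^{\Zb^r}$ induces a map $T_n$ of the periodic box $M^{(\Zb/n\Zb)^r}$.

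\begin{corollary}\label{C-box}
Let $T$ be a finite range $C^{1+\alpha}$ lattice map of $M^{\Zb^r}$ such that every $T_n$ preserves the product volume. Then the infinite product $\mu$ of normalized volumes is invariant, and the Kolmogorov-Sinai entropies of the $T_n$ satisfy
\[
\limsup_{n\to\infty}n^{-r}\,\rh_{\rm KS}(T_n)\le\rh_\mu(T).
\]
\end{corollary}

\begin{proof}
A function of finitely many sites has the same integral in all large boxes as in infinite volume. This proves that $\mu$ is invariant. It also shows that, for fixed $N$, each moment of $J_N^*J_N$ for the group $(\Zb/n\Zb)^r$ eventually equals the corresponding moment for $\Zb^r$. The norms are uniformly bounded, so the finite volume quantities $a_N^{(n)}$ converge to $a_N$.

Proposition~\ref{P-Ruelle} and Theorem~\ref{T-det} for the finite group give $n^{-r}\rh_{\rm KS}(T_n)\le a_N^{(n)}/N$. Let $n\to\infty$ and then $N\to\infty$, and apply Theorem~\ref{T-main}.
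\end{proof}

In the generality of Theorem~\ref{T-main}, periodic boxes cannot replace the infinite system.

\begin{example}\label{E-order}
Let $\phi^t$ be the geodesic flow on the unit tangent bundle $Y$ of a closed hyperbolic surface. Put $\Gamma=\Zb$, $M=\Tb\times Y$ and $c(s)=\cos2\pi s$, and define
\[
T(s,y)_g=\big(s_{g+2},\;\phi^{\,c(s_g)-c(s_{g+1})}(y_g)\big).
\]
For odd $n$, the map $T_n^n$ is the identity, because both $g+2t$ and $g+2t+1$ run through all residues modulo $n$. So $T_n$ has zero entropy and zero exponents for every invariant measure.

On the infinite lattice, take all coordinates independent, with $y_g$ of Liouville law and $s_g$ of density $1+(-1)^gc$. Let $\mu$ be the average of this law and its shift. Then $\mu$ is invariant and has finite relative entropy per site. In $N$ steps the point $y_g$ flows for a time $t_N$ with $\Eb|t_N|\ge N$. Restricting $J_N$ to the $Y$-directions shows that $a_N\ge N-O(1)$. Hence $\rh_\mu(T)\ge1$ by Theorem~\ref{T-main}.
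\end{example}

\appendix

\section{Hamiltonian Lattice Flows}\label{A-flow}

Let $M$ be a compact symplectic manifold, $K\subseteq\Gamma$ a finite set, and $\Phi:M^K\to\Rb$ a smooth function. The formal Hamiltonian $\sum_\gamma\Phi((\gamma x)|_K)$ defines an equivariant finite range vector field $V$ on $X$. For finite $F$, let $E_F$ be the sum of the terms with $K\gamma\cap F\ne\emptyset$. A \emph{Gibbs state} at inverse temperature $b\in\Rb$ is a probability measure whose conditional law on each $M^F$, given the other coordinates, has density proportional to $e^{-bE_F}$ with respect to Liouville measure. The following facts are standard (compare \cite{LLL}), and we verify them in the form used above.

\begin{proposition}\label{P-flow}
The field $V$ generates a flow on $X$ whose time-one map is a lattice map with $\alpha=1$. Every shift-invariant Gibbs state is invariant and has finite relative entropy per site.
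\end{proposition}

\begin{proof}
Extend the local rule of $V$ to a smooth compactly supported function on Euclidean space. Then $V$ is a vector field on $\ell^\infty(\Gamma,\Rb^m)$ with bounded first and second derivatives, and so it generates a flow $T^t$. The same holds for the fields $1_FV$. Their flows $T_F^t$ move only the coordinates in $F$, and they preserve $X$.

The Picard iterates converge in supremum norm, uniformly in $x$, in $F$, and in $|t|\le1$. Each iterate has finite range. At a given site, it is the same for $V$ and for $1_FV$ once $F$ is large. Hence $T^t$ is continuous in the product topology, and $T_F^t\to T^t$ coordinatewise as $F$ increases to $\Gamma$. In particular $T^t$ preserves $X$.

The derivative of $T^t$ solves $\dot D^t=DV(T^tx)D^t$ with $D^0=1$. Since $DV$ is summable, the series of iterated integrals for $D^1$ converges in $\|\cdot\|_1$. Gronwall's inequality gives \eqref{E-Taylor} for $D^1$, with $\alpha=1$. The normal component of $y-x$ is $O(\|y-x\|_\infty^2)$, so \eqref{E-Taylor} also holds for $D=D^1P$.

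With the coordinates outside $F$ fixed, $T_F^t$ is the Hamiltonian flow of $E_F$. It preserves both $E_F$ and Liouville measure, and therefore preserves every Gibbs state. Passing to the limit, so does $T^t$. Finally, $|E_F|\le|K||F|\sup|\Phi|$. So the marginal of a Gibbs state on $M^F$ has density at most $e^{C|F|}$ for some constant $C$.
\end{proof}

\end{document}
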